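\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\QQ{\mathbb Q}
\def\cO{{\mathcal O}}
\def\fu{{\mathfrak u}}
\def\fsl{{\mathfrak{sl}}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\l{\lambda}
\def\o{\omega}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\first}{first}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title{A projective variety that is a cone at every point\\ is a Schubert variety}
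\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complex projective variety which is a cone at each of its points is a Schubert variety of a Kac--Moody group, and we give an algorithm that constructs all such varieties. No assumption is made on the singularities. We list the smooth ones, and thereby settle a question of Landsberg and Manivel on varieties whose only differential invariants are their fundamental forms.
\end{abstract}

\section{Overview}

Landsberg and Manivel \cite{LM} constructed the complex simple Lie algebras from projective geometry. Their construction rests on a local property of the {\it generalized minuscule varieties}, that is, the compact Hermitian symmetric spaces in their homogeneous embeddings. Near any point such a variety is the graph of a system of homogeneous polynomials, so that its only differential invariants are its fundamental forms. Among homogeneous varieties this property detects the generalized minuscule ones. In \cite[Remark 4.2]{LM} they predicted that it would still do so without the assumption of homogeneity, provided it is required at every point.

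We determine all the varieties with this property. It says that each point is the vertex of an affine cone, open in the variety, whose homotheties are projective transformations. In this form it makes sense at singular points too, and we allow arbitrary singularities.

We first show that such a variety is a {\it Schubert variety of a symmetrizable Kac--Moody group}, embedded in its Demazure module. The simple roots, the Cartan matrix, the highest weight and the Weyl group element are all extracted from the geometry. Next we give an algorithm, which adds one dimension at each step, whose outputs are exactly these varieties. Finally we list the smooth ones. They are iterated bundles with minuscule fibers. Thus the prediction of \cite{LM} is false as stated. It is true in Picard number one, and it is true in general if the osculating spaces have constant dimension.

\smallskip

The closest earlier work is that of Fu and Hwang \cite{FH} on {\it Euler-symmetric varieties}, which have the property at a general point. These are very numerous: the blow-up of $\PP^n$ along any smooth subvariety of a hyperplane is one. The toric ones are studied in \cite{Sh}, and characterizations of Hermitian symmetric spaces of tube type among smooth Euler-symmetric varieties are given in \cite{Liu} and \cite{DL}. In the opposite direction, Graham and Kreiman \cite{GK} start with a Schubert variety and study the points at which a transversal slice is a cone. The idea of recognizing a variety by finding a Cartan matrix in it and comparing Bott--Samelson constructions is due to Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW}. They start from smooth $\PP^1$-fibrations, which are not available here. Our use of invariant curves follows \cite{CK}, and our vector fields are analogues of Demazure's roots of a toric variety \cite{De}.

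\section{Statements of main results}

Varieties are complex and irreducible, and $X\subset\PP V$ always denotes a projective variety that spans $\PP V$.

\begin{defi}\label{conical}
A point $x\in X$ is {\em conical} if there are a one-parameter subgroup $\l:\CC^*\to GL(V)$ preserving $X$ and a $\l$-stable affine open neighborhood $C$ of $x$ such that $\lim_{t\to0}\l(t)y=x$ for all $y\in C$, and $\l$ acts freely on $C\setminus\{x\}$. We call $X$ {\em conical} if all its points are.
\end{defi}

For instance, $x$ is conical if some $\l$ preserving $X$ fixes $x$ and acts on the Zariski tangent space as multiplication by $t$. A smooth point is conical if and only if, in suitable adapted coordinates, its only nonzero differential invariants are the fundamental forms (Proposition \ref{forms}).

\subsection{General case}

Let $A=(a_{ij})$ be a symmetrizable generalized Cartan matrix, with simple roots $\a_i$, simple coroots $\a_i^\vee$, simple reflections $s_i$, and $a_{ij}=\la\a_i^\vee,\a_j\ra$. Let $\o$ be a dominant integral weight and $V(\o)$ the irreducible module of highest weight $\o$. For $w$ in the Weyl group, the {\it Demazure module} $V_w(\o)$ is the finite dimensional space generated under the Borel subalgebra by a vector of weight $w\o$. The {\it Schubert variety} $X_w(\o)\subset\PP V_w(\o)$ is the closure of the Borel orbit of the corresponding line.

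\begin{theo}\label{main}
{\rm (Recognition of Schubert varieties.)} Every conical variety $X\subset\PP V$ is projectively equivalent to some $X_w(\o)\subset\PP V_w(\o)$.
\end{theo}

The theorems of Kumar and Mathieu recalled in \S5 then give:

\begin{coro}
A conical variety is normal, projectively normal and Cohen--Macaulay, and has rational singularities. There are only countably many conical varieties up to projective equivalence.
\end{coro}

\noindent{\bf The conical algorithm.}
Fix $A$ and $\o$. An {\it output} consists of a Weyl group element $v$ together with a linear form $\l_\mu$ for each weight $\mu$ in $\Pi_v=\{u\o\mid u\le v\}$. These forms are defined on the span of the $\a_j$ such that $s_j$ occurs in $v$. The first output is $v=1$.

Given an output $v$, choose a node $i$ with $\la\a_i^\vee,v\o\ra>0$. Call $i$ {\it admissible} if for all $\mu\in\Pi_v$
\begin{align}
\la\l_\mu,\a_i\ra&=-\sgn\la\a_i^\vee,\mu\ra,\label{adm1}\\
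\l_\mu-\l_{s_i\mu}&=\a_i^\vee\qquad\text{whenever }\la\a_i^\vee,\mu\ra<0.\label{adm2}
\end{align}
If $s_i$ does not occur in $v$, we use \eqref{adm1} to extend $\l_\mu$ to $\a_i$. Then \eqref{adm2} is vacuous, so a new node is always admissible. If $i$ is admissible, then $s_iv$ is an output. Its set of weights is $\Pi_v\cup s_i\Pi_v$, and its forms are given by $\l_{s_i\mu}=\l_\mu+\a_i^\vee$ when $\la\a_i^\vee,\mu\ra>0$.

\begin{theo}\label{algo}
{\rm (Construction of conical varieties.)} The conical varieties are exactly the $X_w(\o)$ with $w$ an output of the conical algorithm, for some $A$ and $\o$.
\end{theo}

\subsection{Smooth case}

As in \cite{LM}, a {\it minuscule variety} is an irreducible compact Hermitian symmetric space $F$. Let $T_F$ be a maximal torus of the adjoint group $\Aut^0(F)$. A principal $T_F$-bundle on a variety $X'$ amounts to a line bundle on $X'$ for each simple root, and it has an associated bundle with fiber $F$.

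\begin{defi}
A {\em minuscule tower} is a point, or the bundle with minuscule fiber $F$ over a minuscule tower $X'$ obtained by choosing a globally generated line bundle on $X'$ for each simple root of $\Aut^0(F)$.
\end{defi}

\begin{theo}\label{towers}
The smooth conical varieties are exactly the minuscule towers, embedded by complete linear systems.
\end{theo}

When all the line bundles are trivial we get the generalized minuscule varieties. The next result is the corrected form of the prediction in \cite{LM}.

\begin{theo}\label{homog}
Let $X\subset\PP V$ be smooth, and suppose that at every point its only nonzero differential invariants are the fundamental forms. If $X$ has Picard number one, or if for each $k$ the dimension of its $k$-th osculating space is independent of the point, then $X$ is a generalized minuscule variety.
\end{theo}

\begin{rema}
The adjoint varieties are graphs of {\it weighted} homogeneous polynomials \cite{LM,FH2}, and every Schubert variety satisfies Definition \ref{conical} with the word ``freely'' omitted. We do not classify this larger class. Our proof uses freeness in an essential way, through Lemma \ref{fields}.
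\end{rema}

\section{Examples}

\subsection{General case}

Since new nodes are admissible, $X_w(\o)$ is conical whenever $w$ is a product of distinct simple reflections. These varieties are toric. In dimension two they are $\PP^2$, the Hirzebruch surfaces, and the cones over rational normal curves.

Every Schubert subvariety of a minuscule variety is conical. At a torus fixed point one uses the one-parameter subgroup of the torus that works for the ambient variety.

Let $A$ be symmetric, and let $w=s_{i_n}\cdots s_{i_1}$ be {\it $\o$-minuscule} in the sense of Peterson, meaning that $\la\a_{i_k}^\vee,s_{i_{k-1}}\cdots s_{i_1}\o\ra=1$ for all $k$. This property does not depend on the reduced word and is inherited by the minimal coset representatives below $w$ \cite{Pr,St}. So $w$ is an output, with $\l_\mu=-(\mu,\cdot)$. In particular the Schubert varieties attached to Proctor's $d$-complete posets are conical.

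There are other outputs. Take $a\ge0$ and
$$A=\begin{pmatrix}2&-1&-1\\-1&2&-a\\-1&-a&2\end{pmatrix},$$
with $\o$ the first fundamental weight. After three steps we reach $v=s_3s_2s_1$. We record each $\l_{u\o}$ by its values on $\a_1,\a_2,\a_3$:
$$\begin{array}{c|ccccc}
u&1&s_1&s_2s_1&s_3s_1&s_3s_2s_1\\ \hline
\l_{u\o}&(-1,0,0)&(1,-1,-1)&(0,1,-1)&(0,-1-a,1)&(-1,1-a,1)\\
\la\a_1^\vee,u\o\ra&1&-1&0&0&1+a
\end{array}$$
The node $1$ is admissible, and we obtain a conical fourfold with six torus fixed points. For $a=0$ it is the smooth quadric. For $a>0$ the element $s_1v$ is not $\o$-minuscule.

\subsection{Smooth case}

The smallest counterexample to the prediction of \cite{LM} is the cubic scroll in $\PP^4$. Its automorphism group has two orbits, the directrix line and its complement. At a point of each, respectively, it has the affine parametrization
$$(x,y)\mapsto(x,y,xy,x^2y),\qquad\qquad (x,y)\mapsto(x,y,x^2,xy).$$
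Only fundamental forms appear, but the dimension of the second osculating space drops along the directrix.

\section{Local geometry}

We will pass to subvarieties and normalizations, so we need an intrinsic setting. Let $B=TU$ be a connected solvable group, with maximal torus $T$ and unipotent radical $U$, and let $\fu$ be the Lie algebra of $U$. Let $B$ act on a projective variety $Y$ and on an ample line bundle $L$. We call $Y$ {\it $B$-conical} if each $B$-orbit contains a $T$-fixed point, and each $T$-fixed point $r$ satisfies the condition of Definition \ref{conical} for a one-parameter subgroup $\l_r$ of $T$. The fixed points are then finite in number. We write $\o_r$ for the weight of $T$ on the fiber of $L^{-1}$ at $r$.

Let $\theta_r$ be a $T$-eigensection of a power of $L$ that does not vanish at $r$. Put $C_r=\{\theta_r\ne0\}$ and $R_r=\CC[C_r]$. We grade $R_r$ by giving a function of weight $\g$ the degree $-\la\l_r,\g\ra$. Since a dense open set is contracted to $r$, nonconstant eigenfunctions have positive degree. So the {\it chart} $C_r$ is the set of points contracted to $r$ by $\l_r$. A nonempty closed $T$-stable subset of $C_r$ contains $r$, and a $T$-stable open set containing $r$ contains $C_r$. If $Y$ is smooth at $r$, then $C_r$ is $T$-isomorphic to $T_rY$. By freeness, the set $\Phi_r$ of weights of $T_rY$ then lies in the affine hyperplane $\la\l_r,\cdot\ra=1$.

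\begin{prop}\label{forms}
A smooth point $x\in X\subset\PP V$ is conical if and only if, in some affine coordinates adapted to the osculating spaces at $x$, the only nonzero differential invariants are the fundamental forms. In that case, if $\l$ is normalized to act trivially on the line $x$, its weight $k$ has multiplicity in $V$ equal to the dimension of the $k$-th graded piece of the osculating filtration.
\end{prop}

\begin{proof}
The vanishing of the other invariants means that each coordinate in the $k$-th normal space restricts to a homogeneous polynomial of degree $k$ in the tangential coordinates \cite[\S4]{LM}. Multiplying the coordinates of order $k$ by $t^k$ then defines $\l$. Conversely, suppose $x$ is conical, and take a basis of $V^*$ made of eigenvectors of $\l$. On the chart, which is isomorphic to $T_xX$, the resulting affine coordinates are linearly independent homogeneous polynomials. Both assertions follow.
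\end{proof}

\begin{lemm}\label{reduce}
{\rm(a)} Let $X\subset\PP V$ be conical, let $G$ be the identity component of its stabilizer in $GL(V)$, and let $B$ be a Borel subgroup of $G$. Then $X$ is $B$-conical.

{\rm(b)} If $Y$ is $B$-conical, so are its $B$-stable subvarieties and its normalization, and the normalization map is bijective.
\end{lemm}

\begin{proof}
(a) Any one-parameter subgroup of $G$ can be conjugated into $T$, and an isolated fixed point of a one-parameter subgroup of $T$ is $T$-fixed. So each $G$-orbit contains a $T$-fixed point. For any $T$-fixed point $r$, conjugating within the stabilizer of $r$ we may take $\l_r$ in $T$. The weights of $\l_r$ on the Zariski tangent space at $r$ are positive. Hence, in a Levi subgroup of $G$ containing $T$, the root subgroups with $\la\l_r,\a\ra\le0$ fix $r$. The stabilizer of $r$ thus contains a Borel subgroup of this Levi subgroup. By the Bruhat decomposition, every $B$-orbit in $Gr$ contains a Weyl group translate of $r$.

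(b) The case of subvarieties is clear. The normalization of $R_r$ is a nonnegatively graded domain, equal to $\CC$ in degree zero. So there is a single point over $r$, and it is conical for $\l_r$. The rest follows by translating with $B$.
\end{proof}

In the remainder of this section $Y$ is $B$-conical. A {\it $T$-curve} is an irreducible $T$-stable curve.

\begin{lemm}\label{rankone}
If $T$ acts on a $T$-stable subvariety $Z\subset Y$ through a torus of rank at most one, then $\dim Z\le1$.
\end{lemm}

\begin{proof}
Suppose $\dim Z>0$, so that $T$ acts through $\CC^*$. Each fixed point of $Z$ attracts a dense open subset of $Z$, either as $t\to0$ or as $t\to\infty$. Hence there are just two fixed points $r,r'$, and $Z\setminus\{r'\}=Z\cap C_r$ is affine. This forces $\dim Z=1$.
\end{proof}

In particular, the weights at a smooth fixed point have multiplicity one. The eigencoordinates on its chart are therefore unique up to scalars.

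\begin{lemm}\label{curves}
The $B$-orbits are the affine spaces $Ur\subset C_r$. Each $T$-curve $\Gamma$ is the closure of $\exp(\CC\xi)r$, for a fixed point $r$ and an eigenvector $\xi\in\fu$. If $\b$ is the weight of $\xi$ and $r'$ is the other fixed point of $\Gamma$, then
$$\la\l_r,\b\ra=1,\qquad\la\l_{r'},\b\ra=-1,\qquad\o_{r'}=\o_r+(L\cdot\Gamma)\b .$$
\end{lemm}

We call $r$ the {\it upper end}, $r'$ the {\it lower end}, $\b$ the {\it weight} and $\xi$ the {\it field} of $\Gamma$.

\begin{proof}
The orbit $Ur$ is $T$-isomorphic to its tangent space at $r$. There $\l_r$ has positive weights, which are equal to one by freeness. By Lemma \ref{rankone} the $T$-weights are distinct, so they are pairwise nonproportional. Hence the one dimensional $T$-orbits in $Ur$ lie on the coordinate axes. The torus acts on $\Gamma\setminus\{r,r'\}$ through $\b$, and freeness at $r'$ gives the second formula. The third is the usual relation for an equivariant line bundle on $\PP^1$.
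\end{proof}

It follows that if we enlarge $B$ and $T$ to another connected solvable group and maximal torus acting on $(Y,L)$, then $Y$ remains $B$-conical, with the same fixed points, orbits and $T$-curves.

\begin{lemm}\label{fields}
Let $r$ be a fixed point.

{\rm(a)} The action of $\l_r$ on $Y$ is uniquely determined by $r$.

{\rm(b)} Let $\xi\neq0$ be a vector field on $Y$ of weight $\b$. Then $\la\l_r,\b\ra\le1$, with equality if and only if $\xi(r)\ne0$. If equality holds, every vector field on $Y$ of weight $\b$ is a multiple of $\xi$.
\end{lemm}

\begin{proof}
For each $T$-curve $\Gamma$ through $r$, with field $\eta$, there is an eigenfunction of degree one in $R_r$ that is nonzero on $\Gamma$. If $r$ is the upper end, take an eigenfunction whose differential is nonzero on $\eta(r)$. If $r$ is the lower end, take $\eta(\theta_r)/\theta_r$. It is nonzero on $\Gamma$ because $\eta$ moves the only zero of $\theta_r|_\Gamma$. A closed $T$-stable subset of $C_r$ of positive dimension contains a $T$-curve, since its quotient by $\l_r$ has a $T$-fixed point. So $r$ is the only common zero of these functions, and $R_r$ is finite over the subalgebra they generate.

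Any other choice of $\l_r$ gives these functions degree one as well, which proves (a). Moreover, a derivation of $R_r$ that kills them is zero. So there are no nonzero derivations of degree $\le-2$, and a derivation of degree $-1$ is determined by its value at $r$. Derivations of degree $\ge0$ vanish at $r$. As $\xi$ has degree $-\la\l_r,\b\ra$, this proves the first part of (b). Two independent fields of weight $\b$ and degree $-1$ would be commuting locally nilpotent derivations of $R_r$. The orbit of $r$ under their flows would be a surface on which $T$ acts through $\b$, contrary to Lemma \ref{rankone}.
\end{proof}

The next lemma produces copies of $\fsl_2$, defined at first only on two charts.

\begin{lemm}\label{two}
Let $\Gamma$ be a $T$-curve whose ends $p,q$ are smooth points of $Y$. Let $\a\in\Phi_p$ be its tangent weight at $p$, and put $h=\l_p-\l_q$.

{\rm(a)} The normal bundle of $\Gamma$ is a sum of line bundles of degrees $a_\b=\la h,\b\ra$, for $\b\in\Phi_p\setminus\{\a\}$, and $\Phi_q=\{\b-\la h,\b\ra\a\mid\b\in\Phi_p\}$.

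{\rm(b)} Suppose $p$ is the upper end. Let $z$ be the coordinate on $C_p$ along $\Gamma$, and let $e$ be the field of $\Gamma$, scaled so that $e(z)=1$. Suppose $y=1/z$ is regular on $C_q$. Then $y$ is one of the coordinates on $C_q$, the field $f=\partial/\partial y$ extends to $C_p\cup C_q$, and $(e,h,f)$ is an $\fsl_2$-triple of vector fields.

{\rm(c)} In the situation of {\rm(b)}, a nonzero field $\xi$ on $C_p\cup C_q$ with $[h,\xi]=-a\xi$ commutes with $f$ if and only if $a\ge0$ and $(\ad e)^{a+1}\xi=0$.
\end{lemm}

\begin{proof}
(a) The curve is an axis in both charts, so it is smooth. The weights $\b\neq\a$ are distinct modulo $\QQ\a$, so the kernel of $\a$ splits the normal bundle into line bundles. The summand of weight $\b$ at $p$ and degree $a_\b$ has weight $\b-a_\b\a$ at $q$. Pairing with $\l_q$ gives $1=\la\l_q,\b\ra+a_\b$, that is, $a_\b=\la h,\b\ra$. Finally $\la h,\a\ra=2$.

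(b) The function $y$ has degree one on $C_q$, so it is a coordinate. Let $x_\b$ and $x'_\b$ be the remaining coordinates on $C_p$ and $C_q$. After scaling, $x'_\b\equiv y^{a_\b}x_\b$ modulo the square of the ideal $I$ of $\Gamma$. On $C_p$ we have $e=\partial/\partial z$, so $e(y)=-y^2$ and $e(x'_\b)\equiv-a_\b yx'_\b$ modulo $I^2$. On $C_q$ the coefficients of $e$ are quadratic forms, because $\la\l_q,\a\ra=-1$. Therefore
$$e=-y^2\frac{\partial}{\partial y}+\sum_\b\big(-a_\b\,yx'_\b+Q_\b(x')\big)\frac{\partial}{\partial x'_\b},\qquad
h=2y\frac{\partial}{\partial y}+\sum_\b a_\b\,x'_\b\frac{\partial}{\partial x'_\b},$$
where the quadratic forms $Q_\b$ do not involve $y$. Hence $[e,f]=h$. The other two relations express the weights of $e$ and $f$.

The image of $f$ under $\exp(te)$ is regular on $\exp(te)C_q$, and it differs from $f$ by a combination of the global fields $e$ and $h$. So $f$ is regular on $\bigcup_t\exp(te)C_q$. This is a $T$-stable open set containing $p$, so it contains $C_p$.

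(c) The three fields are tangent to $\Gamma$. So the fields on $C_p\cup C_q$ embed, as an $\fsl_2$-module, in the product of the finite dimensional modules $H^0(T_Y/I^kT_Y)$. In a finite dimensional module the assertion is the standard description of lowest weight vectors.
\end{proof}

\section{Proof of the general case}

\noindent{\bf Strategy.}
We first show that a normal $B$-conical variety is swept out from one of its $B$-stable divisors by an action of $SL_2$. Repeating this gives a chain of subvarieties and a sequence of roots and coroots. We then show that the distinct roots are linearly independent, and that their pairings with the coroots fit into a symmetrizable generalized Cartan matrix. The same sequence of operations builds a Schubert variety, and we compare the two.

We write $B_2\subset SL_2$ for the Borel subgroup with Lie algebra $\la h,e\ra$. We use the following facts about a symmetrizable $A$. For (K1)--(K3) see \cite[Chapters 7 and 8]{Ku}, in particular Theorem 8.2.2, and \cite{Ma}. For (K4) see \cite[Chapters 9 and 10]{Kac}.

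\begin{itemize}
\item[(K1)] $X_w(\o)\subset\PP V_w(\o)$ is normal, projectively normal and Cohen--Macaulay, with rational singularities. In particular $H^0(X_w(\o),\cO(1))=V_w(\o)^*$.
\item[(K2)] If $\la\a_i^\vee,v\o\ra>0$, the copy of $SL_2$ attached to $\a_i$ acts on $X_{s_iv}(\o)$, and $SL_2\times^{B_2}X_v(\o)\to X_{s_iv}(\o)$ is birational.
\item[(K3)] The Borel orbits in $X_w(\o)$ are affine cells. Each contains one torus fixed point, which is attractive for some one-parameter subgroup, and these points correspond to the weights in $\Pi_w$. The torus stable curves are orbits of the copies of $SL_2$ attached to real roots.
\item[(K4)] A vector of $V(\o)$ killed by all the Chevalley generators $e_i$ has weight $\o$.
\end{itemize}

\noindent{\bf Construction of an $SL_2$-action.}
For a projective variety $Y$ with an ample line bundle $L$, the connected automorphism group $\Aut^0(Y,L)$ is a linear algebraic group. The kernel of its action on $Y$ is the group of scalars.

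\begin{prop}\label{sweep}
Let $Y$ be normal of dimension $n>0$ and $B$-conical, where $B$ is a Borel subgroup of $G=\Aut^0(Y,L)$. Let $p$ be the fixed point in the open orbit. There exist a $B$-stable prime divisor $D$ and an $\fsl_2$-triple $(e,h,f)$ in the Lie algebra of $G$, with $h$ tangent to $T$, such that:

{\rm(a)} $e$ is the field of a $T$-curve, of weight $\a$ say, from $p$ to the fixed point $q$ in the open orbit of $D$, and $f$ has weight $-\a$;

{\rm(b)} $e\notin[\fu,\fu]$, and the sum $\fu'$ of the weight spaces of $\fu$ other than $\CC e$ is stable under $\fsl_2$;

{\rm(c)} the map $SL_2\times^{B_2}D\to Y$ is birational.
\end{prop}

\begin{proof}
Orbits of unipotent groups on affine varieties are closed, and the open orbit is affine. We first note that $Up=C_p$. Indeed $C_p$ is $U$-stable: the weights of $\fu$ have $\la\l_p,\cdot\ra\le1$, and an orbit meeting $C_p$ has $p$ in its closure, so it is the open orbit. Since $U$ is nilpotent, the stabilizer of $p$ lies in the kernel of a nontrivial homomorphism $\chi:U\to\CC$ that is a $T$-eigenvector. Then $z(up)=\chi(u)$ is a coordinate on $C_p$, of weight $-\a$ for some $\a\in\Phi_p$, and the rational map $z:Y\dashrightarrow\PP^1$ is $B$-equivariant. Let $e\in\fu$ be the field of the $z$-axis, with $e(z)=1$. Then $e\notin[\fu,\fu]$.

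\smallskip
{\it Step 1: the poles of $z$.} Let $D$ be a prime divisor along which $z$ has a pole. It is $B$-stable. Let $q$ be the fixed point in its open orbit. The singular locus of $Y$ and the indeterminacy locus of $z$ are $B$-stable of codimension at least two, so they miss $C_q$. An orbit meeting $C_q$ has $q$ in its closure, so $C_q\subset C_p\cup Uq$, and $D\cap C_q=Uq$ is a coordinate hyperplane $\{y=0\}$. The zero set of $z$ in $C_q$ is closed, $T$-stable and does not contain $q$, so it is empty. Hence $1/z=y^m$ for some $m\geq 1$, after scaling $y$. The $y$-axis is then a $T$-curve of weight $\a/m$ with upper end $p$. So $m=1$, and this curve is the $z$-axis. In particular $q$ and $D$ are unique, and the pole is simple.

Lemma \ref{two} now gives a triple $(e,h,f)$ on $C_p\cup C_q$. To extend $f$ to $Y$, it suffices by normality to show that it is regular at the general point of every other component $E$ of $Y\setminus C_p$.

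\smallskip
{\it Step 2: a second triple.} Let $r$ be the fixed point in the open orbit of $E$. As before $C_r$ is smooth and contained in $C_p\cup Ur$, so $z$ is regular on it. Since $e(z)=1$, the point $r$ is the upper end of a $T$-curve in $E$ with field $e$, and $z$ is the coordinate on $C_r$ along this curve. Let $r'$ be the lower end. It lies in $D$, because $z$ tends to infinity there. Step 1, applied to the normalization of $E$, shows that $\dim Ur'=n-2$.

We claim that $Y$ is smooth at $r'$. Choose eigenvectors $\xi_1,\dots,\xi_{n-2}\in\fu$ whose values at $r'$ are independent. They are commuting derivations of $R_{r'}$ of degree $-1$, and there are eigenfunctions $x_j$ with $\xi_i(x_j)=\delta_{ij}$. Hence $C_{r'}\simeq\CC^{n-2}\times S$, equivariantly for $T$, with the $\xi_i$ acting by translations. The normal affine surface $S$ is toric by Lemma \ref{rankone}, and its two invariant curves are $S\cap D$ and $S\cap E$. The $\xi_i$ kill $z$, as their weights differ from $\a$. So $1/z$ is a character on $S$, and its divisor is $S\cap D$ with multiplicity one. An affine toric surface on which one of the two invariant curves is a principal divisor is smooth. This proves the claim, and shows that $1/z$ is regular on $C_{r'}$.

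Lemma \ref{two} gives a triple $(e,h',f')$ on $C_r\cup C_{r'}$, with $h'=\l_r-\l_{r'}$.

\smallskip
{\it Step 3: $h'=h$ as vector fields.} The axis of $C_r$ transverse to $E$ is a $T$-curve with upper end $p$. Let $\g$ be its weight. The axis $S\cap D$ of $C_{r'}$ is transverse to $E$. Its general point lies in an orbit of dimension greater than $n-2$ in $D$, so its upper end is $q$. Let $\g'$ be its weight. The normal bundle of $E$ has weights $-\g$ at $r$ and $-\g'$ at $r'$, so $\g'\equiv\g$ modulo $\a$.

The forms $\kappa=\l_p-\l_r$ and $\kappa'=\l_q-\l_{r'}$ vanish on $\a$. Consider the quotient by $\QQ\a$ of the rational span of $\Phi_p$. By Lemma \ref{two}(a), $\Phi_p$ and $\Phi_q$ have the same image there, and so do $\Phi_r$ and $\Phi_{r'}$. By the same lemma, both reflections
$$\b\mapsto\b-\la\kappa,\b\ra\g,\qquad\b\mapsto\b-\la\kappa',\b\ra\g$$
carry the first image onto the second. Their product is unipotent and permutes a finite spanning set, so it is the identity. Thus $\kappa=\kappa'$ on $\Phi_p$, which means that $h=h'$.

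\smallskip
{\it Step 4: $f'=f$.} On $C_q$, the coordinate fields $\partial/\partial x'_\b$ are the fields of the axes of $Uq$. So they come from $\fu$ and are regular on $Y$. They commute with $f$. Applying Lemma \ref{two}(c) to both triples, we see that they commute with $f'$ too. Hence the coefficients of the rational field $f-f'$ on $C_q$ depend only on $y$. This field has weight $-\a$, so its coefficients have degree zero and are constant. It is therefore a multiple of $f$. Since $f(y)=f'(y)=1$, it is zero.

\smallskip
Thus $f$ is regular on $Y$. The triple integrates to an action of $SL_2$, which lifts uniquely to $L$. We replace $h$ by its lift $[e,f]$, which differs from $\l_p-\l_q$ by a scalar. This proves (a).

By Lemma \ref{fields}, $e$ and $f$ span their weight spaces in the Lie algebra of $G$. So $\a$ is a positive root of the reductive quotient of $G$, and it is simple because $e\notin[\fu,\fu]$. Then $\fu'$ is the preimage of the nilradical of the corresponding minimal parabolic subalgebra, which proves (b). Finally, the flow of $f$ identifies $\CC\times Uq$ with $C_q$, which proves (c).
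\end{proof}

\begin{lemm}\label{sign}
In the situation of Proposition \ref{sweep}, every fixed point $r$ satisfies
$$\la\l_r,\a\ra=-\sgn\la h,\o_r\ra .$$
If a $T$-curve has tangent weight $\a$ at $r$ and other end $r'$, then $\l_r-\l_{r'}=h$ modulo scalars, and $\la h,\o_r+\o_{r'}\ra=0$.
\end{lemm}

\begin{proof}
Lemma \ref{fields}(b), applied to $e$ and $f$, leaves three cases. If $\la\l_r,\a\ra=0$, then $SL_2$ fixes $r$ and $\la h,\o_r\ra=0$. If $\la\l_r,\a\ra=1$, then $f$ vanishes at $r$ and $e$ does not. The $SL_2$-orbit of $r$ is then a $T$-curve $\Gamma$, and $\la h,\o_r\ra=-L\cdot\Gamma$. The case $-1$ is symmetric. In the second assertion the curve is this $\Gamma$. The Weyl element $s$ of $SL_2$ exchanges $r$ and $r'$, so $\o_{r'}=s\o_r$, and $\l_{r'}=s\l_r=\l_r-h$ by Lemma \ref{fields}(a).
\end{proof}

\noindent{\bf The simple roots.}
Let $X\subset\PP V$ be conical of dimension $n$. Let $Y_n$ be its normalization and $L$ the pullback of $\cO(1)$. Choose a Borel subgroup $B^{(n)}$ of $\Aut^0(Y_n,L)$ and a maximal torus $T_n$ in it, containing the groups of Lemma \ref{reduce}(a).

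Given $Y_k$ with $k>0$, apply Proposition \ref{sweep} to obtain $\a^{(k)}$, a triple $(e^{(k)},h^{(k)},f^{(k)})$ and a divisor. Let $Y_{k-1}$ be the normalization of this divisor. Choose a Borel subgroup $B^{(k-1)}$ of $\Aut^0(Y_{k-1},L)$ and a maximal torus $T_{k-1}$ in it, containing the images of $B^{(k)}$ and $T_k$. Let $\fu_k$ be the Lie algebra of the unipotent radical of $B^{(k)}$.

The maps $Y_{k-1}\to Y_k$ are injective, and we use them to identify points. Let $r_k$ be the fixed point in the open orbit of $Y_k$. Put $o=r_0$ and $\o=\o_o$.

\begin{prop}\label{roots}
For $1\le k\le n$:

{\rm(a)} $T_k\to T_{k-1}$ is surjective;

{\rm(b)} $\o$ and the distinct elements among $\a^{(1)},\dots,\a^{(k)}$ form a basis of the rational characters of $T_k$;

{\rm(c)} $\la h^{(k)},\a^{(l)}\ra\le0$ if $l<k$ and $\a^{(l)}\ne\a^{(k)}$;

{\rm(d)} if $\a^{(k)}$ differs from all $\a^{(l)}$ with $l<k$, then $e^{(k)}$ acts trivially on $(Y_{k-1},L)$;

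{\rm(e)} the weights of $\fu_k$ are nonnegative integer combinations of $\a^{(1)},\dots,\a^{(k)}$.
\end{prop}

\begin{proof}
We use induction on $k$, noting that (b) and (e) hold for $k=0$. Write $\a,e,h,f$ for the data at level $k$, and pull characters back to $T_k$.

For $l<k$ let $\xi_l\in\fu_k$ be the field of the $T$-curve from $r_l$ to $r_{l-1}$. By Lemma \ref{fields}, it spans the weight space of $\a^{(l)}$ in $\fu_k$, and it restricts on $Y_l$ to a nonzero multiple of $e^{(l)}$. In particular $\xi_l\notin[\fu_k,\fu_k]$. Suppose $\a^{(l)}\ne\a$. Then $\xi_l$ spans a weight space of $\fu_k'$, so it lies in a single irreducible $\fsl_2$-summand. If it were not a lowest weight vector, it would be a multiple of $[e,[f,\xi_l]]\in[\fu_k,\fu_k]$. So it is one, and (c) follows.

Let $\bar e\in\fu_{k-1}$ be the image of $e$. If $\a=\a^{(l)}$ for some $l<k$, then $e$ is a multiple of $\xi_l$. So $\bar e$ is the field of a $T$-curve of $Y_{k-1}$, and it is an eigenvector of $T_{k-1}$. Otherwise, by (c) and by (e) for $k-1$, the eigenvalues of $h$ on $\fu_{k-1}$ are $\le0$. Since $[h,\bar e]=2\bar e$, we get $\bar e=0$. This is (d).

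Put $Z=SL_2\times^{B_2}Y_{k-1}$. As $Y_k$ is normal and $Z\to Y_k$ is birational,
\begin{equation}\label{proj}
Y_k=\Proj\bigoplus_{m\ge0}H^0(Z,L^m).
\end{equation}
Let $S$ be the identity component of the centralizer of $\bar e$ in $T_{k-1}$. It acts on $(Z,L)$, commuting with $SL_2$, and hence on $(Y_k,L)$. This action commutes with $h$ and with the kernel of $\a$ in $T_k$, so it commutes with $T_k$. By maximality of $T_k$, we have lifted $S$ to a subgroup of $\ker\a\subset T_k$. In both of the cases above, $S$ and $h$ generate $T_{k-1}$. This proves (a).

An element of $\ker\a$ that acts trivially on $(Y_{k-1},L)$ acts trivially on $(Z,L)$. So the rational characters of $T_k$ are spanned by $\a$ and those of $T_{k-1}$. If $\a$ is new, then $S=T_{k-1}$ lifts to $\ker\a$, so $\a$ is independent of the characters of $T_{k-1}$. This proves (b).

A lowest weight vector in $\fu'_k$ commutes with the flow of $f$, and this flow sweeps out a dense subset of $Y_k$ from $Y_{k-1}$. So such a vector has nonzero image in $\fu_{k-1}$. The other weights of $\fu'_k$ are obtained by adding multiples of $\a$. This proves (e).
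\end{proof}

\noindent{\bf The Cartan matrix.}
Denote the distinct $\a^{(k)}$ by $\a_i$, $i\in I$, and write $\a^{(k)}=\a_{i_k}$. We call the elements of $I$ {\it letters}. Let $\first(i)$ and $\last(i)$ be the least and the greatest $k$ with $i_k=i$. Put
$$h_i=h^{(\last(i))},\qquad m_i=\la h_i,\o\ra,\qquad\e_j(r)=\la\l_r,\a_j\ra .$$
We have $m_i\ge0$, since $e^{(\last(i))}$ vanishes at $o$. Say that the pair $(i,j)$ is {\it determined} if $\first(j)\le\last(i)$, and in that case put $a_{ij}=\la h_i,\a_j\ra$. These are integers, with $a_{ii}=2$ and $a_{ij}\le0$ for $i\ne j$.

If $i_k=i$, apply Lemma \ref{sign} to the curve from $r_k$ to $r_{k-1}$, both in $Y_k$ and in $Y_{\last(i)}$. It shows that $h_i$ maps to $h^{(k)}$, and that
\begin{equation}\label{jump}
\e_j(r_k)-\e_j(r_{k-1})=a_{ij}\qquad\text{whenever $(i,j)$ is determined.}
\end{equation}

\begin{lemm}\label{cartan}
The determined entries extend to a symmetrizable generalized Cartan matrix $A=(a_{ij})_{i,j\in I}$.
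\end{lemm}

\begin{proof}
Suppose that $(i,j)$ and $(j,i)$ are both determined and $a_{ji}=0$. For $k=\first(i)$, the points $r_k$ and $r_{k-1}$ lie in $Y_{\last(j)}$, and their weights differ by a multiple of $\a_i$. So $\e_j(r_k)=\e_j(r_{k-1})$ by Lemma \ref{sign}, and $a_{ij}=0$ by \eqref{jump}.

It remains to choose the other entries. Write $i\prec j$ if $\first(i)<\first(j)$, in which case $(j,i)$ is determined. Call $i$ a {\it support} of $j$ if $i\prec j$ and $a_{ji}<0$. Call it a {\it parent} of $j$ if in addition $(i,j)$ is determined, so that $a_{ij}<0$. A {\it chain to $j$} is a sequence of letters ending with $j$, in which each letter is a support of the next and the first letter $i$ has $m_i>0$. For $k=\first(j)$ we have $\la h_j,\o_{r_{k-1}}\ra>0$, and $\o-\o_{r_{k-1}}$ is a combination of the $\a_i$, $i\prec j$, with positive coefficients. So a letter $j$ without supports has $m_j>0$, and every letter has a chain. By Proposition \ref{roots}(d) and Lemma \ref{sign}, for each fixed point $r$ of $Y_{\first(j)-1}$,
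\begin{equation}\label{early}
\e_j(r)\in\{0,-1\},\qquad\text{and}\qquad\e_j(r)=-1\iff\la h_j,\o_r\ra>0 .
\end{equation}
Let $i$ be a parent of $j$. We prove three facts.

\smallskip
(i) {\it The letter $i$ occurs exactly once before position $\first(j)$, and $a_{ij}=-1$.} For $k<\first(j)$, the number $\la h_j,\o_{r_k}\ra$ is nondecreasing in $k$. By \eqref{early}, $\e_j(r_k)$ drops at most once, and by one. By \eqref{jump}, it drops by $|a_{ij}|$ at each occurrence of $i$.

\smallskip
(ii) {\it Every chain to $j$ contains $i$.} Otherwise, let $j$ be the first letter with parent $i$ that has a chain avoiding $i$. If $m$ is a letter of this chain with $i\prec m\prec j$, then $(i,m)$ is determined but $i$ is not a parent of $m$. So $a_{mi}=0$. Let $k=\first(i)$, and consider the curve from $r_k$ to $r_{k-1}$. Apply to it successively the Weyl elements of the copies of $SL_2$ at the levels $\first(m)$, for these letters $m$ in increasing order. We obtain a $T$-curve in $Y_{\first(j)-1}$ with ends $r,r'$ and tangent weight $\a_i$ at $r$.

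The coefficients of $\o-\o_{r'}$ are nonnegative. By induction along the chain, they are positive on all the letters of the chain before $j$. Hence $\la h_j,\o_{r'}\ra>0$ and $\e_j(r')=-1$. Lemma \ref{sign} gives $\e_j(r)=-1+a_{ij}=-2$, contrary to \eqref{early}.

In particular $j$ has only one parent. Indeed, if $i\prec i'$ were two of them, a chain to $i$ followed by $j$ would avoid $i'$.

\smallskip
(iii) {\it Either $a_{ji}=-1$, or $a_{ji}=-2$ and $i$ is the only support of $j$.} Let $k<k'$ be the first two occurrences of $i$. By (i), $k<\first(j)<k'$. Since $\e_i(r_k)=1$ and $\e_i(r_{k'-1})=-1$, formula \eqref{jump} gives
$$\sum_{k<l<k'}a_{i_li}=-2 .$$
If $a_{ji}\neq-1$, then $a_{ji}=-2$ and all the other terms vanish. If $j$ had another support, a chain to $j$ through that support would contain $i$, by (ii). The letter following $i$ in this chain would contribute a second nonzero term.

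\smallskip
Now define numbers $d_j$, each an integral power of two, in the order $\prec$. If $j$ has a parent $i$, let $d_j=d_i/|a_{ji}|$. Otherwise let $d_j$ be the largest $d_m$ over the supports $m$ of $j$, or $1$ if there are none. By (i), $d_ia_{ij}=d_ja_{ji}$ whenever both entries are determined.

We claim that $d_m\le d_j$ if $m$ is a support of $j$ other than its parent. This is clear if $j$ has no parent. If it has a parent $i$, then $d_j=d_i$ by (iii). Every letter that has supports has one whose $d$ is at least as large as its own. So there is a chain to $m$ along which $d$ is nonincreasing. By (ii) this chain contains $i$, so $d_m\le d_i=d_j$.

Hence for each undetermined pair $(m,j)$, the number $a_{mj}=d_ja_{jm}/d_m$ is a nonpositive integer. These entries complete the matrix.
\end{proof}

\begin{rema}
The undetermined entries have no geometric meaning. Richmond and Slofstra \cite{RS} found the same freedom in the isomorphism problem for Schubert varieties of full flag varieties.
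\end{rema}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A$ as in Lemma \ref{cartan} and a weight $\o$ with $\la\a_i^\vee,\o\ra=m_i$, and put $w_k=s_{i_k}\cdots s_{i_1}$. By Proposition \ref{roots}(b), matching the $\a_j$ and $\o$ defines a linear map from the Cartan subalgebra of the Kac--Moody algebra to the Lie algebra of $T_k$. We show by induction that
$$(Y_k,L)\simeq(X_{w_k}(\o),\cO(1)),$$
compatibly with this map, and that $r_k$ has weight $w_k\o$. For $k=0$ both sides are points.

Let $i=i_k$. On $(Y_{k-1},L)$ the coroot $\a_i^\vee$ acts as $h^{(k)}$ does, by the definition of $A$ and $\o$. In particular $\la\a_i^\vee,w_{k-1}\o\ra>0$. If $k=\first(i)$, both $e^{(k)}$ and the Chevalley generator $e_i$ act trivially on $(Y_{k-1},L)$. Otherwise both induce nonzero fields of weight $\a_i$. These are proportional by Lemma \ref{fields}, and we rescale the triple to make them equal. So the two actions of $B_2$ on $(Y_{k-1},L)$ coincide. By \eqref{proj}, (K1) and (K2), we obtain an $SL_2$-equivariant isomorphism at level $k$. It is compatible with the Cartan subalgebra, because the kernel of $\a_i$ commutes with $SL_2$ on both sides.

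Write $w=w_n$. By (K1), $V^*$ is a subspace of $H^0(Y_n,L)=V_w(\o)^*$. Up to a scalar, each $e_i$ acts on $Y_n$ as the field of a $T$-curve. By Lemma \ref{curves} applied to $X$, and by uniqueness, this field comes from the stabilizer of $X$ in $GL(V)$. So the annihilator of $V^*$ in $V_w(\o)$ is stable under all the $e_i$. If it were nonzero, it would contain the highest weight vector by (K4). Then all the linear forms on $V$ would vanish at the image of $o$ in $X$, which is absurd. So $V=V_w(\o)$ and $X=X_w(\o)$.
\end{proof}

\subsection{Proof of Theorem \ref{algo}}

Let $X$ be conical. Lemma \ref{sign}, applied to $Y_k$, shows that the forms $\l_r$ satisfy \eqref{adm1} and \eqref{adm2} for the node $i_k$, and that they are the forms the algorithm produces. So $w_1,\dots,w_n$ are successive outputs.

Conversely, we show that for every output $w$ and every $\mu\in\Pi_w$, the form $\l_\mu$ takes the value $1$ on the tangent weight at $\mu$ of each $T$-curve of $X_w(\o)$ through $\mu$. Suppose this holds for $v$, and let $i$ be admissible. By \eqref{adm1} and \eqref{adm2}, $\l_{s_i\mu}=s_i\l_\mu$ for all $\mu\in\Pi_{s_iv}$.

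By the Borel fixed point theorem, each $T$-curve of $X_{s_iv}(\o)$ is the image of a $T$-curve in $SL_2\times^{B_2}X_v(\o)$. The latter either lies in one of the two $T$-stable fibers over $\PP^1$, or dominates $\PP^1$. In the first case its image lies in $X_v(\o)$ or in $s_iX_v(\o)$, and the claim follows by induction and symmetry. In the second case its weight is proportional to $\a_i$. By (K3) its image is an orbit of the $SL_2$ attached to $\a_i$, and the claim follows from \eqref{adm1}.

Now regard $\l_\mu$ as a one-parameter subgroup, acting on the affine chart of the attractive point $\mu$. For each $T$-curve through $\mu$, choose an eigenfunction that vanishes at $\mu$ and is nonzero on the curve. These functions have positive degree for $\l_\mu$, and the ring of the chart is finite over the algebra they generate. So $\l_\mu$ contracts the chart to $\mu$. If a nontrivial root of unity fixed another point of the chart, its fixed locus would contain a $T$-curve through $\mu$. This is impossible, since $\l_\mu$ has weight one on that curve. Thus the torus fixed points are conical, and by (K3) so are all the points. \qed

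\section{Proofs of the smooth case}

Let $X\subset\PP V$ be smooth and conical. By Theorem \ref{main} and (K1), the embedding is given by a complete linear system. We work with a Borel subgroup $B$ of $\Aut^0(X,\cO(1))$, and take $\theta_r\in V^*$.

Call a $T$-curve an {\it edge} if its tangent weight at an end $r$ is a vertex of the convex hull of $\Phi_r$. By Lemma \ref{two}(a) this does not depend on the end. The convex hull of the $\o_r$ has at $\o_r$ the tangent cone spanned by $\Phi_r$. So the edges correspond to the edges of this polytope, and they connect all the fixed points.

Let $\Gamma$ be an edge of degree $d$ with ends $p,q$, and let $z$ be its coordinate on $C_p$. The only monomial on $C_p$ with the weight of $\theta_q/\theta_p$ is $z^d$. So after scaling
\begin{equation}\label{edge}
\theta_q=z^d\theta_p .
\end{equation}
Hence $y=1/z$ is regular on $C_q$ and $C_q\setminus C_p=\{y=0\}$. The components of $X\setminus C_p$ form a basis of the Picard group, because $C_p$ is an affine space. The edge meets just one of them, transversally. So {\it the class of an edge through $p$ belongs to the dual basis.}

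\subsection{Criteria for homogeneity}

\begin{proof}[Proof of Theorem \ref{homog}]
By Proposition \ref{forms}, $X$ is conical. Let $\Gamma$ be an edge with upper end $p$ and lower end $q$. Lemma \ref{two} gives a triple $(e,h,f)$ on $C_p\cup C_q$. We claim that $f$ extends to $X$.

If the Picard number is one, then $X\setminus C_p$ is irreducible. So the complement of $C_p\cup C_q$ has codimension at least two, and the claim is clear.

Suppose instead that the osculating spaces have constant dimensions. Normalize each $\l_r$ by $\la\l_r,\o_r\ra=0$. By Proposition \ref{forms}, $h=\l_p-\l_q$ has trace zero on $V^*$. We have $h\theta_q=-d\theta_q$. Also $e\theta_p=0$ for reasons of degree, so $e\theta_q=dy\theta_q$ by \eqref{edge}. Setting $f\theta_q=0$ therefore extends the action of $\fsl_2$ from $R_q$ to $R_q\theta_q\supset V^*$. The subspace $V^*$ is stable under $e$ and $h$, and $f$ is locally nilpotent, so $V^*$ generates a finite dimensional module.

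For $k>0$, the map $e^k$ between the eigenspaces of $h$ in $V^*$ with eigenvalues $-k$ and $k$ is thus injective. Since the trace is zero, all these maps are bijective. By the Lefschetz decomposition, $V^*$ is generated under $e$ by vectors of eigenvalue $-k$ killed by $e^{k+1}$, that is, by lowest weight vectors. So $f$ preserves $V^*$. It is then a derivation of the homogeneous coordinate ring of $X$, which proves the claim.

Hence the two ends of every edge lie in one orbit of the automorphism group. As every orbit contains a fixed point, $X=G/P$ is homogeneous, with $G$ semisimple. The subgroup $\l_r$ acts with weight $-1$ on the nilradical of the stabilizer of $r$, which is dual to $T_rX$. So this nilradical is abelian and $X$ is Hermitian symmetric. Its embedding is complete, so it is generalized minuscule.
\end{proof}

\subsection{Minuscule towers}

\begin{proof}[Proof of Theorem \ref{towers}]
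Let $X=X_w(\o)$ be smooth and conical of positive dimension, presented as in \S5. Let $J=\{j\in I\mid m_j>0\}$. The point $o$ is the only $B$-fixed point, so it lies on every nonempty closed $B$-stable subset. The closures of the one dimensional cells are edges through $o$, with tangent weights $-\a_j$ for $j\in J$. Their classes $\ell_j$ form a basis of $H_2(X)$. So we can label the components $D_j$ of $X\setminus C_o$ in such a way that they form the dual basis. Then $\cO(D_j)$ is the globally generated line bundle attached to the $j$-th fundamental weight.

By Lemma \ref{sign}, $\e_j(o)=-1$ for $j\in J$ and $\e_j(o)=0$ otherwise. Hence each $\b\in\Phi_o$ involves exactly one $\a_j$ with $j\in J$, with coefficient $-1$. We call $j$ the {\it type} of $\b$. The corresponding $T$-curve has positive degree on $D_j$ and degree zero on the other $D_i$. Applying its field to the section of $\cO(D_j)$ that vanishes on $D_j$, as in Lemma \ref{fields}, we see that the coordinate $x_\b$ has poles only along $D_j$.

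Suppose this curve is an edge, with other end $r$. Then
$${\rm div}(x_\b)=D'+\sum_{i\ne j}n_iD_i-D_j,\qquad n_i\ge0,$$
where $D'$ is the closure of $\{x_\b=0\}$. The components of $X\setminus C_r$ are $D'$ and the $D_i$ with $i\ne j$. The basis dual to them is
\begin{equation}\label{dual}
\ell_j,\qquad\ell_i+n_i\ell_j\quad(i\ne j).
\end{equation}
Choose $k\in J$ such that $D_k$ has the largest degree in $\PP V$. Comparing degrees, we see that $n_k=0$ for every edge of type $j\ne k$.

\medskip
\noindent{\bf The special fiber.}
Let $\phi:X\to X'$ be the contraction defined by the multiples of $\sum_{j\ne k}D_j$, and let $F$ be the reduced fiber through $o$. The ring $R'$ of regular functions on $X\setminus\bigcup_{j\ne k}D_j$ is the ring of an affine neighborhood of $\phi(o)$. It contains the $x_\b$ of type different from $k$. By (K1), the weight of each nonconstant eigenfunction in $R'$ involves some $\a_j$ with $j\in J\setminus\{k\}$. So $F\cap C_o$ is the linear subspace spanned by the axes of type $k$. Since $F$ is $B$-stable, it is smooth and irreducible. It has only one cell of dimension one, so it is a minuscule variety by Theorem \ref{homog}.

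Let $\Gamma$ be an edge of type $k$ through $o$, with tangent weight $\g$ and other end $q$. Put $h_\Gamma=\l_o-\l_q$. We claim that
\begin{equation}\label{free}
\la h_\Gamma,\b\ra\ge0\qquad\text{for all }\b\in\Phi_o .
\end{equation}
For $\b$ of type $k$ this follows from Lemma \ref{two}(a), because $T_F$ is globally generated. By linearity, it remains to treat the weight $\b$ of an edge $\Gamma'$ of type $j\ne k$.

Let $Z$ be the component through $o$ of the fixed locus of the identity component of $\ker\b\cap\ker\g$. By comparing types, $\b$ and $\g$ are the only elements of $\Phi_o$ in the plane they span. So $Z$ is a smooth toric surface. It is paved by its intersections with the cells of $X$, which are affine spaces and orbits of the centralizer of this subtorus in $B$. The closure of a one dimensional cell of $Z$ contains the zero dimensional cell $o$, so it is $\Gamma$ or $\Gamma'$. Thus $Z$ is $\PP^2$ or a Hirzebruch surface.

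Suppose $\la h_\Gamma,\b\ra=-m<0$. Then $\Gamma$ is a section of self-intersection $-m$ and $\Gamma'$ is a ruling. The opposite section passes through the other end $r$ of $\Gamma'$. It is an edge by Lemma \ref{two}(a), and its class is $\ell_k+m\ell_j$. By \eqref{dual} we get $n_k=m>0$, a contradiction. This proves \eqref{free}.

\medskip
\noindent{\bf The bundle structure.}
An eigenfunction in $R'$ is regular along $\Gamma$, and its leading term along $\Gamma$ is a section of a symmetric power of the conormal bundle. By \eqref{free} this section lies in a summand of degree zero. So $h_\Gamma$ vanishes on the weight of the function. Hence $h_\Gamma$ acts trivially on $X'$, and the elements of $R'$ involve only variables $x_\b$ with $\la h_\Gamma,\b\ra=0$. A weight $\b$ of type $k$ is a convex combination of weights $\g$ of edges of type $k$. Since $\la h_\Gamma,\g\ra=2$, it has $\la h_\Gamma,\b\ra>0$ for some $\Gamma$. Therefore $R'$ is the polynomial ring in the variables of the other types.

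So $\phi$ is a linear projection on $C_o$. The $B$-translates of $C_o$ cover $X$, so $X'$ and $\phi$ are smooth. Every fiber has translates arbitrarily close to $F$, and $F$ is rigid by Bott's theorem \cite{Bo}. Hence all the fibers are isomorphic to $F$. The subgroups $\l_x$ descend to $X'$ and act as homotheties on its tangent spaces. So $X'$ is conical in any complete embedding, and by induction on the dimension it is a minuscule tower.

The $\l_r$ with $r\in F$ induce on $F$ a Weyl group orbit of nonzero coweights of the simple group $\Aut^0(F)$. So $T$ maps onto a maximal torus $T_F$ of this group. The $h_\Gamma$ induce the coroots of a spanning set of roots, so they generate a copy of $T_F$ acting on $X$ over $X'$. Since $T_F$ is its own centralizer in $\Aut(F)$, the equivariant identifications of the fibers with $F$ form a principal $T_F$-bundle, and $X$ is the associated bundle. The line bundle $M_\delta$ attached to a root $\delta$ is the summand of weight $\delta$ in $\phi_*T_{X/X'}$.

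Choose the positive roots compatibly with $B$. Each positive root $\delta$ is the weight of a $T$-curve in $F$. The field of this curve is vertical, because it has nonzero weight for a torus acting trivially on $X'$. So it is a section of $M_\delta$ that does not vanish at $\phi(o)$. The base locus of $M_\delta$ is $B$-stable and misses the only $B$-fixed point of $X'$, so it is empty. Thus $X$ is a minuscule tower.

\medskip
\noindent{\bf The converse.}
Let $X\to X'$ be the last step of a minuscule tower, and assume by induction that $X'$ is $B'$-conical. The chosen line bundles can be $B'$-linearized, so $B'\times T_F$ acts on $X$. For each positive root $\delta$ the bundle $M_\delta$ is globally generated. Its sections are vertical vector fields, and together these generate on every fiber the maximal unipotent subgroup of $\Aut^0(F)$. So any point of $X$ can be moved by $\Aut^0(X)$ to a $T_F$-fixed point $r$ lying over a torus fixed point $r'$ of $X'$.

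The lift of $\l_{r'}$ acts on the fiber through a one-parameter subgroup of $T_F$. After correcting it by another one, we may assume that it acts with weight one on the tangent space to the fiber at $r$. It then acts with weight one on $T_rX$. All these automorphisms are linear in a complete embedding, so $X$ is conical.
\end{proof}

\end{document}
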